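\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mF}{\mathcal F}
\newcommand{\mH}{\mathcal H}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\newcommand{\mT}{\mathcal T}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\eps}{\epsilon}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\ol}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Covariant charged sectors have finite statistics:\\
a viewpoint from the Lorentz group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Superselection theory yields antiparticles and a compact gauge group for sectors with finite statistics. For charges localized in spacelike cones, finiteness is known to follow from an isolated mass shell. We derive it from Lorentz symmetry. Given a Haag-Kastler net in four dimensions, with Haag duality for one family of contractible causally complete regions, we prove that every irreducible Poincar\'e covariant representation of positive energy which is localizable in spacelike cones, or in double cones, obeys Bose or Fermi parastatistics of finite order. The same holds on the forward light cone for covariant hypercone localized charges generating the same factor as the vacuum. No mass gap, particle content, split property or Bisognano-Wichmann property is assumed.

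\medskip\noindent
{\bf Mathematics Subject Classification.} 81T05, 46L37, 46L60\\
{\bf Keywords.} Algebraic quantum field theory, superselection sectors, infinite statistics.
\end{abstract}

\section{Introduction}

Doplicher, Haag and Roberts showed that locality leaves three possibilities for a charge localized in double cones: para-Bose statistics of finite order, para-Fermi statistics of finite order, and infinite statistics \cite{DHR71,DHR74}. The existence of conjugates and the reconstruction of fields and of a compact gauge group \cite{DR90} concern the first two. The third is usually discarded by assumption.

\medskip

For massive particles this assumption is a theorem. Fredenhagen proved it for DHR sectors \cite{Fre81}. Buchholz and Fredenhagen then showed that an isolated mass shell implies both localizability in spacelike cones and finite statistics \cite{BF82}; see \cite{Dop} for a review. These arguments rest on the mass gap. In low dimension infinite statistics does occur, even for covariant sectors of positive energy \cite{Fre94,BCL98}. In the opposite direction, Guido and Longo proved that DHR and BF sectors with finite statistics are Poincar\'e covariant, assuming for instance the split property for spacelike cones and duality for contractible causally complete regions \cite{GL92}.

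\medskip

With massless particles in view, Buchholz and Roberts moved to the forward light cone and analysed simple charges localized in hypercones \cite{BR14}. Ciolli, Ruzzi and Vasselli treated double cones, spacelike cones and hypercones together by means of covariant charge transporters \cite{CRV}. They obtain a permutation symmetry in general, and conjugates on the subcategory of objects with finite statistics. This leaves the question whether any covariant sector of positive energy is lost by that restriction.

\medskip

We answer it in two situations, assuming (relative) Haag duality for a family of contractible causally complete regions labelled by the discs of the celestial sphere.

\emph{First}, in Minkowski space, \emph{every irreducible Poincar\'e covariant representation of positive energy which is localizable in these regions has finite statistics}. This includes all such BF and DHR sectors, and is a converse to the theorem of Guido and Longo. A sector of positive energy and infinite statistics must therefore break the Lorentz symmetry.

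\emph{Secondly}, on the forward light cone, \emph{every covariant hypercone localized charge of positive energy which generates the same factor as the vacuum has finite statistics}.

Both statements are contained in Theorem \ref{main}. To our knowledge, finite statistics of charges localized in unbounded cones has previously been derived only from an isolated mass shell.

\medskip

The mechanism is the non-amenability of the Lorentz group. A subgroup $\Gamma$ of $SO(2,1)$ has a spectral gap in the vacuum, and yet leaves invariant many pairs of causally disjoint regions. A charged state is almost $\Gamma$-invariant on remote invariant regions, and the gap converts this approximate symmetry into an exact normal left inverse.

Several ingredients have known ancestors. Using a spectral gap in this way is in the spirit of Popa's rigidity arguments \cite{Pop08}, and the gap itself comes from Furstenberg's argument on invariant measures \cite{Fur76}. The relation between conditional expectations and central vectors of the standard form is studied in \cite{BMO20}. Left inverses obtained from norm convergence of translated states appear in \cite{Fre81}. The inequality in Proposition \ref{other} adapts the one behind the index-statistics relation \cite{DHR71,Lon89}. Proposition \ref{nonzero} is a form of the monogamy of entanglement, cf.\ \cite{Wer89}.

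\medskip

In \S\ref{net} we introduce the regions, the net and the charges, and discuss examples. In \S\S\ref{perm}--\ref{left} we construct $\Gamma$-invariant algebras and normal left inverses on remote ones. In \S\ref{sites} positivity of the energy is used to obtain left inverses on their commutants as well. In \S\S\ref{large}--\ref{stat} these are turned into a global left inverse with non-zero statistics parameter. The limits of the result are discussed in \S\ref{concl}.

\section{The observable net}\label{net}

\subsection{The set of indices}\label{indices}

The metric has signature $(+,-,-,-)$. We identify $\vec n\in S^2$ with the null vector $n=(1,\vec n)$. A \emph{disc} is an open round disc $D\subset S^2$, and $D^c$ is the interior of its complement. The Lorentz group acts transitively on discs. We write $D_\pm=\{\pm n_3>0\}$.

In the \emph{Minkowski case} the spacetime is $\mM=\bR^4$, and $K$ consists of all translates of the cones
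\[
o_D=\{x:\ x\cdot n>0 \text{ for all } n\notin D,\quad x\cdot n<0\text{ for some } n\in D\}.
\]
In the \emph{light cone case} $\mM=V_+$, and $K$ consists of the regions $o_D$ defined as the causal completions in $V_+$ of the half-spaces of the unit hyperboloid with ideal boundary $D$. Explicitly, in the two cases,
\[
o_{D_+}=\Big\{x_0>\sqrt{x_1^2+x_2^2},\ x_3>\sqrt{x_0^2-x_1^2-x_2^2}\Big\},\qquad
o_{D_+}=\{x\in V_+: 2x_3>|x^2-1|\}.
\]

The map $D\mapsto o_D$ is isotone and Lorentz covariant, and the open causal complement of $o_D$ is $o_D^\perp=o_{D^c}$. In the Minkowski case this is seen as follows. If $x\in o_D$ and $y\in o_{D^c}$, then $(x-y)\cdot n$ takes both signs, so $x-y$ is spacelike. Conversely, $\ol{o_D}$ contains the rays $\bR_+n$, $n\in\ol D$, and an open set spacelike to these lies in $o_{D^c}$.

We need two geometric facts.
\begin{itemize}
\item[\textbf{G1}] If $\ol{D'}\subset D$, then $o_{D'}+b\subset o_D$ for $b$ in a non-empty open set. In the light cone case this holds for all small $b\in V_+$.
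\item[\textbf{G2}] Each $o\in K$ contains an element of $K$ spacelike to any given compact subset of $\mM$. In the Minkowski case, $o$ and any translate of $o$ contain a common element of $K$.
\end{itemize}
In the Minkowski case take $b$ with $b\cdot n>0$ off $D$ and $b\cdot n<0$ on $\ol{D'}$. This gives \textbf{G1}, and $o_{D'}+tb$ with $t$ large gives \textbf{G2}. In the light cone case \textbf{G2} follows by shrinking the disc. For \textbf{G1} we may assume $D'=D_+$ and
$o_D=\{2(x_3\cosh t+x_0\sinh t)>|x^2-1|\}$ with $t>0$. It then suffices to note that on $o_{D_+}$ the coordinate $x_0$ is bounded away from $0$ and $(x+b)^2-x^2=O(|b|x_0)$.

\subsection{Observable net and covariant charges}\label{charges}

Let $\mO\mapsto\mA(\mO)$ be a local net of von Neumann algebras over the double cones of $\bR^4$, on a separable Hilbert space $\mH$. It is covariant under a continuous unitary representation $U$ of the proper orthochronous Poincar\'e group, with the spectrum condition and a unique, cyclic vacuum vector $\Omega$. We put $\alpha_g=\ad U(g)$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$.

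For $S$ open, $\mA_0(S)$ is the *-algebra generated by the $\mA(\mO)$ with $\ol\mO\subset S$, and $\mA(S)=\mA_0(S)''$. Set $\mR=\mA(\mM)$. In the Minkowski case $\mR=\mB(\mH)$. As in \cite{CRV}, we assume that $\mR$ is a \emph{factor} and that \emph{relative Haag duality} holds on the set of indices:
\begin{equation}\label{dual}
\mA(o^\perp)'\cap\mR=\mA(o),\qquad o\in K .
\end{equation}
In the light cone case we also assume additivity: $\mA(\mO)\subset\bigvee\mA(\mO_i)$ when the $\mO_i$ cover $\ol\mO$. By the Reeh-Schlieder argument $\Omega$ is cyclic for every $\mA(o)$. In the Minkowski case this needs no additivity, since $o$ contains a translate of each double cone.

\begin{defn}\label{charge}
A \textbf{covariant charge} is a representation $\pi$ of $\mA_0(\mM)$ on $\mH$ with the following properties.
\begin{itemize}
\item[(i)] $\pi(\mA_0(\mM))''=\mR$.
\item[(ii)] For every $o\in K$ there is a unitary $V\in\mR$ with $\pi=\ad V$ on $\mA_0(o^\perp)$. We call $V$ a \textbf{frame at $o$}.
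\item[(iii)] There is a continuous unitary representation $U_\pi$ of the covering of the Poincar\'e group, with the spectrum condition, such that $\beta_g=\ad U_\pi(g)$ satisfies $\beta_g\pi=\pi\alpha_g$ whenever $g\mM\subset\mM$.
\item[(iv)] For such $g$, if $V$ is a frame at $o$ and $go\subset\tilde o\in K$, then $gV:=U_\pi(g)VU(g)^*$ is a frame at $\tilde o$.
\end{itemize}
\end{defn}

In the Minkowski case (i) is irreducibility and (iv) follows from (iii).

A frame at $o$ is a frame at every larger region. Frames at $o_D$ are also called frames at $D$. For frames $V_i,V_j$ we write $u_{ij}=V_i^*V_j$; these are the charge transporters. If both are frames at $o$, then $u_{ij}\in\mA(o)$ by \eqref{dual}. Hence $B(o):=V\mA(o)V^*$ does not depend on the frame $V$ at $o$. If $\Sigma\subset S^2$ is open and connected, a chain of overlapping discs shows that
\begin{equation}\label{chain}
u_{ij}\in\mA[\Sigma]:=\bigvee_{D\subset\Sigma}\mA(o_D)
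\qquad\text{for frames at discs contained in }\Sigma .
\end{equation}

\subsection{Meaningful examples}\label{examples}

\begin{enumerate}
\item \emph{The DHR and BF sectors.} In the Minkowski case each $o\in K$ contains double cones and spacelike cones. So every irreducible Poincar\'e covariant representation of positive energy satisfying the criterion of \cite{DHR71} or of \cite{BF82} is equivalent to a covariant charge. The regions in $K$ are contractible and causally complete, so \eqref{dual} is an instance of the duality considered in \cite{GL92}. By covariance it is a condition on the single region $o_{D_+}$.

\item \emph{Hypercone localized charges.} Hypercones are the causal completions of convex geodesic cones of the hyperboloid \cite{BR14}. Each $o_D$ contains one, and if $\ol D\subset D'$ there is one between $o_D$ and $o_{D'}$. Relative duality for hypercones thus gives $\mA(o_D^\perp)'\cap\mR\subset\mA(o_{D'})$. Taking $D'=gD$ and letting $g\to1$ yields \eqref{dual}. The transporters of a covariant cocycle in the sense of \cite{CRV} provide frames and Lorentz covariance. Definition \ref{charge} adds condition (i) and covariance, with positive energy, under future translations.

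\item \emph{Duality for free fields.} We check \eqref{dual} in the Minkowski case for the free scalar field of mass $m\ge0$. This is not used later. Write $(x_0,x_1,x_2)=\tau w$ with $w$ in the hyperbolic plane $H^2$, and put $\mu=(m^2+p_3^2)^{1/2}$. The one-particle space is $L^2(\bR)\otimes L^2(H^2)$. Let $\frac14+\nu^2$ be the Laplacian of $H^2$. The kernel $e^{i\mu\tau w\cdot w'}$ is the operator $\mathrm{const}\cdot(\mu\tau)^{-1/2}K_{i\nu}(-i\mu\tau)$, where $K_{i\nu}$ is the Macdonald function. So, up to a fixed phase, the real subspace of $o_{D_\pm}$ is a direct integral over $\nu>0$ of copies of
\[
\mK_\nu^\pm=\ol{\mathrm{span}}_{\bR}\{K_{i\nu}(-i\mu\tau)g:\ \tau>0,\ g\in C_c^\infty(\{\pm x_3>\tau\},\bR)\}.
\]
Define the invertible real-linear map
\[
T_\nu h=e^{\pi\nu/2}\mu^{i\nu}h-e^{-\pi\nu/2}\,\ol{\mu^{i\nu}h},
\]
which multiplies the symplectic form by $2\sinh\pi\nu$. Then $K_{i\nu}(-i\mu\tau)g=c_\nu T_\nu(j_\tau g)$, with $c_\nu\ne0$ and $j_\tau=\mu^{-i\nu}J_{i\nu}(\mu\tau)$. The function $j_\tau$ is entire in $p_3$ of exponential type $\tau$, so $j_\tau g\in L^2(\bR_\pm)$. As $\tau\to0$, $\tau^{-i\nu}j_\tau$ tends boundedly to a non-zero constant, while $\tau^{i\nu}$ runs through all phases. Therefore $\mK_\nu^\pm=c_\nu T_\nu L^2(\bR_\pm,\bC)$. These spaces are symplectic complements, and \eqref{dual} follows from \cite{Ara63}.
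\end{enumerate}

\section{Lorentz covariance and the statistics of charged representations}

Throughout this section $\pi$ is a covariant charge. We use standard forms, the Powers-St{\o}rmer inequality, Takesaki's theorem on conditional expectations and Connes cocycles as in \cite{Tak}.

\subsection{Permutation symmetry}\label{perm}

Let $V_0$ be a frame at $D_0$, where $\ol{D_0}\subset D$. On $\mA_0(o_D)$ the morphism $\rho=\ad V_0^*\circ\pi$ equals $\ad u_{02}$ for any frame $V_2$ at $D^c$. By \eqref{dual} it extends to a normal endomorphism of $\mA(o_D)$. Given frames $V_1,V_2$ at discs $D_1,D_2$ such that $\ol{D_0},\ol{D_1},\ol{D_2}$ are disjoint, set
\begin{equation}\label{eps}
\eps=u_{02}u_{01}u_{20}u_{10}.
\end{equation}
The transporter $u_{20}$ commutes with $\mA[S^2\setminus(\ol{D_0}\cup\ol{D_2})]$. By \eqref{chain}, $\eps$ is therefore independent of $V_1$, and likewise of $V_2$. Exchanging the two frames gives $\eps=\eps^*$.

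For $D_1\subset D$ and $D_2\subset D^c$ we get the usual statistics operator $\eps=\rho(u_{01})u_{10}\in\mA(o_D)$. Taking both discs in $D^c$ shows that $\eps$ commutes with the range of $\rho^2$. For frames at $n$ separated discs in $D^c$, left multiplication of $u_{0i_1}\cdots u_{0i_n}$ by $\rho^{k-1}(\eps)$ exchanges $i_k$ and $i_{k+1}$. So these operators generate a representation of the permutation group $S_n$, whose equivalence class is independent of $V_0$.

\begin{defn}
The charge $\pi$ has \textbf{finite statistics} if, for some $n$, the symmetrizer or the antisymmetrizer of $S_n$ is represented by $0$.
\end{defn}

For DHR and BF sectors this is the usual notion, since all Young diagrams occur when the statistics is infinite \cite{DHR71,BF82}.

\subsection{Invariant algebras}\label{inv}

Let $s_1,s_2$ be boosts of large rapidity along the $x_1$ and $x_2$ axes. They generate a Schottky group $\Gamma$. It is free, so we may lift it to the covering group. It commutes with the translations along $e_3$ and acts freely and properly discontinuously on $D_\pm$. Its limit set $\Lambda$ is a Cantor subset of the equator. The letter $s$ always ranges over $\{s_1,s_2\}$.

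\begin{lem}\label{gap}
The $U(\Gamma)$-invariant vectors are the multiples of $\Omega$. There is $\kappa>0$ such that
\[
\|\chi-\omega|_N\|\le\kappa\max_s\|\chi\circ\alpha_s-\chi\|^{1/2}
\]
for every $\alpha_\Gamma$-invariant von Neumann algebra $N$ for which $\Omega$ is separating, and every normal state $\chi$ of $N$.
\end{lem}
\begin{proof}
A unit vector orthogonal to $\Omega$ defines a probability distribution of $(p_1/p_0,p_2/p_0)$ on the closed unit disc, in a $\Gamma$-equivariant way. A sequence of almost invariant such vectors would give an invariant probability measure. But a probability measure invariant under $s_i$ is carried by the two fixed points of $s_i$, and the two pairs are disjoint. Hence
\[
\|\xi-\langle\Omega,\xi\rangle\Omega\|\le\tfrac\kappa2\max_s\|U(s)\xi-\xi\|,\qquad\xi\in\mH,
\]
for some $\kappa$. Apply this to the vector representing $\chi$ in the natural cone of $(N,\Omega)$, and use the Powers-St{\o}rmer inequality.
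\end{proof}

The invariant regions at our disposal lie in
\[
G=\{x\in\mM:\ x\cdot n>0\text{ for all }n\in\Lambda\}.
\]
We put $\mT=\pi(\mA_0(G))'\cap\mR$. In the light cone case $G=V_+$ and $\mT=\bC$. In the Minkowski case we do not know beforehand that $\mT$ is trivial, and the next lemma serves as a substitute.

\begin{lem}\label{tail}
In the Minkowski case $\mT$ is a factor, and it is pointwise fixed by the translations along $e_3$.
\end{lem}
\begin{proof}
Future time translations map $\mT'=\pi(\mA_0(G))''$ into itself. So the time translates of its centre generate an invariant abelian algebra. By positivity of the energy the time translations are inner on this algebra \cite{Bor66}, hence trivial. The past translates of $G$ exhaust $\bR^4$, so the centre lies in $\pi(\mA_0(\bR^4))'=\bC$.

Let $t\in\mT$ have Arveson spectrum, for the translations along $e_3$, in $\{|q|\ge q_0\}$ with $q_0>0$. We must show that $t=0$. Let $m$ be the bottom of the energy spectrum of $U_\pi$. By Lorentz invariance the joint spectrum lies in $\{p^2\ge m^2\}$. Let $\mH_d\ne0$ be the spectral subspace $p_0\le m+d$. For $d>0$ small we have $|p_3|\le q_0/2$ on $\mH_d$. Then $|p_3|\ge q_0/2$ on $t\mH_d$ and $t^*\mH_d$, and so $p_0\ge m+2d$ there.

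For $\xi,\eta\in\mH_d$ and $A$ local, consider the functions of time
\[
\langle t^*\xi,\pi(\alpha_\tau A)\eta\rangle,\qquad\langle\xi,\pi(\alpha_\tau A)t\eta\rangle .
\]
Their frequencies lie in $[d,\infty)$ and $(-\infty,-d]$ respectively, and they agree for large $\tau$. A bounded function which vanishes on a half-line and has a gap in its spectrum is zero. So both functions vanish, and $t^*\mH_d=0$ by irreducibility.

It follows that $t^*U_\pi(\tau e_0)\pi(A)\mH_d=0$ for large $\tau$, and by analyticity for $\tau=0$. Thus $t=0$.
\end{proof}

Let $\mZ\subset K$ be a non-empty $\Gamma$-invariant family. We denote by $B(\mZ)$ the von Neumann algebra generated by $\mT$ and all $V'V^*$, with $V,V'$ frames at members of $\mZ$. We put $M(\mZ)=V^*B(\mZ)V$, which does not depend on the choice of such a frame $V$. It contains $\mA(o)$ for $o\in\mZ$, and the unitaries $V^*(\gamma V)$ for $\gamma\in\Gamma$. The algebra $B(\mZ)$ is invariant under $\beta_\Gamma$, and $M(\mZ)$ under $\alpha_\Gamma$.

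Call a disc \emph{wandering} if its closure lies in $D_+$ or in $D_-$ and its $\Gamma$-translates have disjoint closures. A \emph{system of sites} is a sequence $o_i=o_{D_i}$, $i\ge0$, where the $D_i$ have disjoint closures inside one wandering disc. For a set $I$ of indices we write $M_I=M(\{\gamma o_i:\gamma\in\Gamma,\ i\in I\})$. In the Minkowski case we also allow a common translation of all sites along $e_3$. It preserves $G$ and $\mT$ and commutes with $\Gamma$, so it can be ignored in proofs.

\begin{lem}\label{comm}
\begin{itemize}
\item[(i)] If $\ol\mO\subset G\cap o^\perp$ for all $o\in\mZ$, then $\pi(\mA(\mO))$ commutes with $B(\mZ)$, and $\mA(\mO)$ commutes with $M(\mZ)$. In particular, $M(\mZ)\subset\mA(o_{D_\pm})$ if all members of $\mZ$ lie in $o_{D_\pm}$.
\item[(ii)] $M_I$ and $M_{I'}$ commute if $I\cap I'=\emptyset$. If $V_*$ is a frame at the hemisphere opposite to the sites and $V_k$ is a frame at $o_k$, $k\notin I$, then $u_{k*}$ commutes with $M_I$.
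\end{itemize}
\end{lem}
\begin{proof}
(i) We have $\pi=\ad V$ on $\mA(\mO)$ for all the frames involved. The last claim follows from $o_{D_\mp}\subset G$ and \eqref{dual}.

(ii) We may take $I$ finite. Let $\Sigma$ be the complement of $\Lambda\cup\bigcup_{\gamma\in\Gamma,\,i\in I}\gamma\ol{D_i}$. This open set is connected: the removed discs are disjoint and locally finite in their hemisphere, and the two hemispheres are joined through the gaps of $\Lambda$. By (i), $\mA[\Sigma]$ commutes with $M_I$. By \eqref{chain} it contains $u_{k*}$ and all the transporters belonging to $I'$. The remaining generators of $M_{I'}$ form the set
\[
V_k^*\mT V_k=u_{k*}(V_*^*\mT V_*)u_{*k},\qquad k\in I'.
\]
By (i), $V_*^*\mT V_*$ and $M_I$ lie in the algebras of opposite hemispheres, so they commute.
\end{proof}

Fix wandering discs $D^\pm\subset D_\pm$. For $k\ge1$ let $o_k^\pm=o_{D^\pm}\pm ke_3$ in the Minkowski case. In the light cone case let $o_k^\pm=o_{D_k^\pm}$, where $\ol{D^\pm_{k+1}}\subset D^\pm_k\subset D^\pm$ and the discs shrink to a point. Set
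\begin{align*}
\mZ_k^\pm&=\{\gamma o_l^\pm:\ \gamma\in\Gamma,\ l\ge k\},\\
\mF_k^\pm&=\mR\cap\{\pi(A):\ A\in\mA(\mO),\ \ol\mO\subset G\cap o^\perp\text{ for all }o\in\mZ_k^\pm\}'\ \supset\ B(\mZ_k^\pm).
\end{align*}

A compact subset of $G$ is spacelike to all members of $\mZ_k^\pm$ once $k$ is large. In the light cone case this holds because the diameters of the $\gamma D_k^\pm$ tend to $0$ uniformly in $\gamma$. In the Minkowski case, $(x\mp le_3)\cdot n=x\cdot n\pm ln_3$ is positive on $\ol{\Gamma D^\pm}$ for large $l$, since $n_3$ vanishes there only on $\Lambda$, and it is negative at the opposite pole. Consequently
\begin{equation}\label{cap}
\bigcap_k(\mF_k^+\vee\mF_k^-)=\mT .
\end{equation}
We shall use repeatedly that the norms of a normal functional on a decreasing sequence of von Neumann algebras converge to its norm on their intersection.

We now measure invariance modulo $\mT$. Let $B\supset\mT$ be a $\beta_\Gamma$-invariant von Neumann algebra. Let $L^2(B)$ be its standard form, $J$ the conjugation, and $W$ the canonical implementation of $\Gamma$. For $\xi\in L^2(B)$ put
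\[
\Delta(\xi)=\max_s\big\|(\omega_{W(s)\xi}-\omega_\xi)|_{(\mT\vee J\mT J)'}\big\| .
\]
Fix a type $\mathrm{III}_1$ factor $R_\infty$ with separable predual, and a faithful normal state $\varphi$ on it. For a normal state $\psi$ of $B$ put
\[
\delta(\psi,B)=\max_s\inf_v\big\|(\psi\circ\beta_s^{-1})\otimes\varphi-(\psi\otimes\varphi)\circ\ad v^*\big\|_{B\otimes R_\infty},
\]
where $v$ runs over the unitaries of $\mT\otimes R_\infty$. This quantity increases with $B$.

\begin{lem}\label{almost}
\begin{itemize}
\item[(i)] The vector $\psi^{1/2}$ of the natural cone satisfies $\Delta(\psi^{1/2})\le2\,\delta(\psi,B)^{1/2}$.
\item[(ii)] $\delta(\psi,\mF_k^+\vee\mF_k^-)\to0$ for every normal state $\psi$ of $\mB(\mH)$. Moreover $\delta(\omega,\mF_k^+\vee\mR')\to0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) The two states compared in $\delta$ have the cone vectors $W(s)\psi^{1/2}\otimes\varphi^{1/2}$ and $vJvJ(\psi^{1/2}\otimes\varphi^{1/2})$. The unitary $vJvJ$ commutes with $(\mT\vee J\mT J)'\otimes1$. Now use the Powers-St{\o}rmer inequality.

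(ii) By Lemma \ref{tail}, $\mT\otimes R_\infty$ is a factor of type $\mathrm{III}_1$. Any two of its normal states are approximately unitarily equivalent in norm \cite{CS78}. So $\delta(\psi,\mT)=0$, and the first claim follows from \eqref{cap}. The second is new only in the light cone case. There $\bigcap_k(\mF_k^+\vee\mR')\subset\pi(\mA_0(V_+))'=\mR'$, and $\beta_s=\alpha_s$ on $\mR'$.
\end{proof}

\subsection{Normal left inverses}\label{left}

Let $M$ be a von Neumann algebra for which $\Omega$ is separating, and let $C\subset M$ be a weakly dense union of an increasing sequence of von Neumann subalgebras. Let $\theta$ be a unital *-morphism of $C$ into a von Neumann algebra $B$ with separable predual. A \emph{left inverse} of $\theta$ is a normal completely positive map $\phi:B\to M$ with
\[
\phi(\theta(c)\,b\,\theta(c'))=c\,\phi(b)\,c',\qquad c,c'\in C,\ b\in B .
\]
Its support is that of $\omega\phi$, and belongs to $Q=\theta(C)'\cap B$.

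\begin{lem}\label{canon}
Suppose there is a non-zero left inverse. Then there is a largest support $e$ of left inverses, and it is central in $Q$. There is a unique faithful normal conditional expectation $E:eBe\to Qe$ with $\omega\phi(b)=\omega\phi(E(ebe))$ for all left inverses $\phi$ and all $b\in B$. In particular $e$ and $E$ are preserved by the symmetries of $(M,\omega,\theta,B)$.
\end{lem}
\begin{proof}
Left inverses are stable under countable convex combinations and under composition with $\ad w$, for $w\in Q$ unitary. This gives $e$ and its centrality.

Let $\phi$ have support $e$, and divide it by the central element $\phi(1)$. The resulting map is faithful on $eBe$ and multiplicative on $N=(\theta(C)e)''$. So it identifies $N$ with a direct summand $Mz$, through $\theta(c)e\mapsto cz$, and becomes a conditional expectation onto $N$ preserving $\omega\phi$. The summand is the same for any two such $\phi$, as one sees from their sum.

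Thus the modular group of $\omega\phi$ leaves $N$ invariant and acts there as the modular group of $\omega$. It also leaves $N'\cap eBe=Qe$ invariant, and Takesaki's theorem gives a unique $\omega\phi$-preserving expectation $E$ onto $Qe$.

If $\phi'$ also has support $e$, the cocycle $(D\omega\phi':D\omega\phi)_t$ commutes with $N$, hence lies in $Qe$. It is then the cocycle of a weight of the form $\chi\circ E$, so $E$ preserves $\omega\phi'$. For a general $\phi'$ consider $\phi+\phi'$.
\end{proof}

Let $\mZ_1\supset\mZ_2\supset\cdots$ be non-empty $\Gamma$-invariant families, and write $M_k=M(\mZ_k)$. An $\alpha_\Gamma$-invariant von Neumann algebra $M\supset M_1$ is \emph{admissible} if $\Omega$ is separating for it and
\[
C=\bigcup_k(M\cap M_k')
\]
is weakly dense in $M$. We then set $B=VMV^*$, for a frame $V$ at a member of $\mZ_1$. For $c\in M\cap M_k'$ we set $\theta(c)=VcV^*$, with $V$ a frame at a member of $\mZ_k$. Neither definition depends on the frame, and $\theta\alpha_\gamma=\beta_\gamma\theta$.

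The next result is the step in which the spectral gap produces an exact object.

\begin{prop}\label{exist}
Let $M$ be admissible, and let $\xi\in L^2(B)$ be a unit vector with $\kappa\Delta(\xi)^{1/2}<1$. Then $\theta$ has a unital left inverse $\phi$ with
\[
\|\omega_\xi|_B-\omega\phi\|\le2\kappa^{1/2}\Delta(\xi)^{1/4}.
\]
\end{prop}
\begin{proof}
Let $J_0$ be the modular conjugation of $(M,\Omega)$, which commutes with $U(\Gamma)$, and put
\[
N_k=(M_k\vee J_0M_kJ_0)' .
\]
These algebras increase, they are $\alpha_\Gamma$-invariant, and $\Omega$ is separating for them.

For a frame $V$ at a member of $\mZ_k$, let $\hat V:\mH\to L^2(B)$ be the canonical implementation of $\ad V:M\to B$. Changing $V$ multiplies $\hat V$ on the right by $wJ_0wJ_0$ with $w\in M_k$. Hence $\sigma|_{N_k}=\ad\hat V$ defines a representation $\sigma$ of $N=\bigcup_kN_k$. We have
\[
\hat V^*W(\gamma)\hat V=c_\gamma J_0c_\gamma J_0\,U(\gamma),\qquad c_\gamma=V^*(\gamma V)\in M_k ,
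\]
so $\sigma\alpha_\gamma=\ad W(\gamma)\circ\sigma$. Furthermore $\sigma(N)$ commutes with $\mT\vee J\mT J$, because $\mT\subset B(\mZ_k)$. Lemma \ref{gap}, applied to each $N_k$, gives
\[
\|\omega_\xi\circ\sigma-\omega|_N\|\le\kappa\Delta(\xi)^{1/2}<1 .
\]

Thus $\sigma$ is not disjoint from the defining representation of $N$. Since $N$ contains $C$ and $J_0CJ_0$, its commutant lies in the centre of $M$. Let $z\in N'$ be the largest projection whose subrepresentation is quasi-contained in $\sigma$. It is non-zero and $\Gamma$-invariant. So $z\Omega\in\bC\Omega$, and $z=1$.

Therefore $\omega$ defines a normal state of $\sigma(N)''$, at the same distance from $\omega_\xi$. After amplification it is represented by a vector $\eta\in L^2(B)\otimes\ell^2$ with $\|\eta-\xi\otimes e_1\|^2\le\kappa\Delta(\xi)^{1/2}$. The isometry $L:x\Omega\mapsto\sigma(x)\eta$, $x\in N$, satisfies
\[
Lc=\theta(c)L,\qquad LJ_0cJ_0=J\theta(c)JL,\qquad c\in C .
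\]
So $\phi(b)=L^*bL$ commutes with $J_0CJ_0$ and lies in $M$. This is a unital left inverse, and $\omega\phi=\omega_\eta|_B$.
\end{proof}

\subsection{Left inverses on sites and on their commutant}\label{sites}

Fix a system of sites with frames $V_i$, where $V_0$ is a frame at a disc with closure in $D_0$. Let $V_*$ be a frame at the opposite hemisphere. Let $M$ be either $M_{\ge0}$ or $M_{\ge0}\vee\mR'$. In the second case we include $\mR'$ in the algebras $M_{<k}$.

By Lemma \ref{comm}, $M$ is admissible for the sequence $M_{\ge k}$, $k\ge1$, and $C$ contains the weakly dense algebra $\bigcup_kM_{<k}$. We identify $B$ with $M$ by means of $V_0$, so that
\[
\theta(c)=u_{0k}\,c\,u_{k0},\qquad c\in M\cap M_{\ge k}' .
\]
On $\bigcup_kM_{<k}$ this agrees with $\rho=\ad u_{0*}$. So $\rho$ is a normal endomorphism of $M$, and it is the identity on $M_{\ge1}$. By \eqref{eps}, $\eps=\rho(u_{0k})u_{k0}=u_{0k}\rho(u_{k0})$ for $k\ge1$, and $\eps$ commutes with $\rho^2(M)$.

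The maps $\theta$ and $\rho$ need not agree on all of $C$. They do agree on the support of a left inverse, and this has the following consequences.

\begin{lem}\label{ident}
Let $\phi$ be a unital left inverse of $\theta$, with support $f$, and put $\lambda=\phi(\eps)$. Then $\phi$ is a left inverse of $\rho$, and $f,\lambda\in\rho(M)'\cap M$. Moreover
\[
\phi(\eps\rho(b)\eps)f=\rho(\phi(b))f,\qquad\phi(q\eps)=\lambda q,
\qquad b\in M,\ q\in\rho(M)'\cap M .
\]
\end{lem}
\begin{proof}
The first assertions follow from normality. For $c\in C$ and $d=\theta(c)-\rho(c)$ we get $\phi(d^*d)=0$, so $\theta(c)f=\rho(c)f$.

Let $b\in M_{<k}$. Then $\eps\rho(b)\eps=\rho(u_{0k})b\rho(u_{k0})$, and $\phi(b)$ commutes with $M_{\ge k}$. Hence $\phi(\eps\rho(b)\eps)=\theta(\phi(b))$. This gives the first identity on $M_{<k}$, and by normality on $M$.

The operator $q$ commutes with $M_{\ge1}$, and $\eps q\eps=u_{01}qu_{10}=\theta(q)$. So $q\eps f=\eps\rho(q)f$, and we apply $\phi$.
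\end{proof}

Positivity of the energy now excludes a vanishing statistics parameter at the level of normal functionals.

\begin{prop}\label{nonzero}
Let $D$, $\rho$ and $\eps$ be as in \S\ref{perm}. If a normal positive functional $\chi$ on $\mA(o_D)$ vanishes on $\rho(\mA(o_D))\,\eps\,\rho(\mA(o_D))$, then $\chi=0$.
\end{prop}
\begin{proof}
Call a projection $p$ \emph{exclusive on $D$} if it commutes with $\pi(\mA_0(o_D))$ and
\[
pVV'^*p=0
\]
for some frames $V,V'$ at two discs with disjoint closures contained in $D$. The relation then holds for all such pairs. Indeed, by \eqref{chain}, moving $V$ replaces $VV'^*$ with $VV'^*\cdot V'wV'^*$, where $V'wV'^*\in\pi(\mA_0(o_D))''$. The frame $V'$ is moved by taking adjoints.

Write $\chi=\omega_\zeta$ with $\zeta\in\mH$, and let $p$ project onto the closure of $V_0\rho(\mA(o_D))\zeta$. The formula $\eps=\rho(u_{01})u_{10}$ shows that $p$ is exclusive on $D$. It remains to prove that exclusive projections vanish.

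\smallskip
\emph{Translates of $p$.} Let $\ol{D'}\subset D$. We claim that $\beta_{-b}(p)$ is exclusive on $D'$ for $b$ in a non-empty open set. By \textbf{G1} it commutes with $\pi(\mA_0(o_{D'}))$. We also need frames $V,V'$ at separated discs in $D'$ such that $bV,bV'$ are again such frames, because $\beta_b(VV'^*)=(bV)(bV')^*$. In the Minkowski case they exist by \textbf{G2}. In the light cone case they exist, for small $b\in V_+$, by \textbf{G1} and Definition \ref{charge}(iv).

\smallskip
\emph{Left inverses annihilate exclusive projections.} By Lemma \ref{almost} and Proposition \ref{exist}, for sites inside $o_k^+$ with $k$ large, $M=M_{\ge0}\vee\mR'$ has a unital left inverse $\phi$. In the Minkowski case we translate the sites back to the origin. From now on $V_i$ denotes the frames of these sites. Applying a Lorentz transformation to $p$, we may assume $D'=D_0^c$.

Let $p'$ be exclusive on $D_0^c$, and put $p_i=V_i^*p'V_i$. By \eqref{dual},
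\[
p_0\in\mA(o_0^\perp)'=\mA(o_0)\vee\mR' .
\]
So $p_i=u_{i0}p_0u_{0i}$ lies in $M\cap M_{\ge i+1}'$. By exclusivity the projections $p_i$, $i\ge1$, are mutually orthogonal.

For $j\ge1$ the unital positive map $\phi_j=\phi\circ\ad u_{0j}$ of $M$ fixes $M\cap M_{\ge j}'$ pointwise. Furthermore $\phi_i(p_i)=\phi(p_0)$ lies in $M\cap M_{\ge1}'$. Hence
\[
\phi_1\circ\cdots\circ\phi_n(p_i)=\phi(p_0),\qquad1\le i\le n .
\]
Summing over $i$ gives $n\phi(p_0)\le1$ for all $n$. So $\phi(p_0)=0$. In other words $p'f=0$, where $f\ne0$ now denotes the support of $\phi$ in $B=V_0MV_0^*$.

\smallskip
\emph{Analyticity.} We have obtained $pU_\pi(b)f=0$ for $b$ in an open set. By the spectrum condition, the closed span $\mK$ of the subspaces $U_\pi(b)f\mH$ is the same for every non-empty open set of translations $b$.

The projection $f$ commutes with $\pi(\mA_0(o_0))$. So $\mK$ is invariant under $\pi(\mA(\mO))$ whenever a translate of $\ol\mO$ lies in $o_0$. In the Minkowski case this covers all double cones, and in the light cone case we use additivity. Thus the projection onto $\mK$ lies in $\mR'$. It also lies in $\mR$, because $f$ commutes with $\mR'$ and $\beta_{-b}(\mR')\subset\mR'$ for $b\in V_+$. Hence $\mK=\mH$ and $p=0$.
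\end{proof}

For the rest of this subsection $M=M_{\ge0}$ and $Q=\rho(M)'\cap M$. The algebra $Q$ is also the relative commutant of the inclusion $M'\subset\rho(M)'$. Let $\bar e$ be the largest support of the left inverses of this inclusion, a central projection of $Q$.

\begin{prop}\label{other}
The support $f$ of a unital left inverse $\phi$ of $\theta$ satisfies $f\le\bar e$.
\end{prop}
\begin{proof}
Let $b_1,\dots,b_n\in M$. The Schwarz inequality for the elements $\rho(b_i)\eps$ reads
$[\phi(\eps\rho(b_i^*b_j)\eps)]\ge[\lambda b_i^*b_j\lambda]$. With Lemma \ref{ident} this gives the matrix inequality
\[
[\rho\phi(b_i^*b_j)]\ \ge\ [f\lambda\,b_i^*b_j\,\lambda f].
\]
So $Z(b\otimes\xi)=b\lambda f\xi$ defines a contraction from the Stinespring space $M\otimes_{\rho\phi}\mH$ to $\mH$.

The algebra $\rho(M)'$ acts normally on this space by $\hat x(b\otimes\xi)=b\otimes x\xi$, commuting with the action of $M$. The map $Z$ intertwines the actions of both $M$ and $M'$. Hence $x\mapsto Z\hat xZ^*$ is a left inverse of $M'\subset\rho(M)'$. It vanishes on $1-\bar e$, and therefore
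\[
\lambda g=0,\qquad g:=f(1-\bar e).
\]

Since $g\le f$, the relation $g\eps f=\eps\rho(g)f$ from the proof of Lemma \ref{ident} gives $g\eps g=\eps g\rho(g)$. So
\[
\phi(g\eps g)=\phi(\eps g)g=(\lambda g)^*g=0 .
\]
Proposition \ref{nonzero} then applies to $\omega\phi(g\cdot g)$ on $\mA(o_0)$. It gives $\omega\phi(g)=0$, that is, $g=0$.
\end{proof}

\subsection{Left inverses on large algebras}\label{large}

So far left inverses have been found far from the charge. We now pass to algebras which exhaust $G$.

Fix $j\ge1$. Choose a system of sites inside $o_j^-$, translated in the same way as $o_j^-$. Denote its algebras by $\hat M=M_{\ge0}$ and $\hat B\subset B(\mZ_j^-)$. Put
\[
M^j=\bigvee_l\big(\hat M\vee M(\mZ_l^+)\big)' .
\]
Let $\Sigma$ be the complement of the closure of the $\Gamma$-orbit of the disc of $o_j^-$. It is connected and contains $D_+$. In the Minkowski case, $\mA[\Sigma]$ and frames at discs are understood here as translated by $-je_3$. By Lemma \ref{comm}(i),
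\[
M(\mZ_1^+)\subset\mA(o_{D_+})\subset\mA[\Sigma]\subset M^j\subset\hat M' .
\]
So $M^j$ is admissible for the sequence $\mZ_l^+$. Let $B^j$ and $\theta_j$ be the associated objects.

The morphism $\theta_j$ is the identity on $\mR'$, and it agrees with $\pi$ on the local algebras occurring in the definition of $\mF_j^-$. Its relative commutant therefore lies in $\mF_j^-$. Lemma \ref{canon} gives a $\Gamma$-equivariant completely positive contraction
\[
E_j:B^j\to\mF_j^-,\qquad E_j(b)=E(ebe),
\]
which preserves $\omega\phi$ for every left inverse $\phi$ of $\theta_j$. We put $E_j=0$ if there is no non-zero left inverse.

\begin{prop}\label{fill}
There are $\delta_0>0$ and an increasing function $h$ on $[0,\delta_0]$, with $h(\delta)\to h(0)=0$ as $\delta\to0$, such that the following holds for all $j$, all $\delta\le\delta_0$ and all $\beta_\Gamma$-invariant von Neumann algebras $\mD\subset B^j$.
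\begin{itemize}
\item[(i)] If $\psi$ is a normal state of $\mD\vee\hat B$ with $\delta(\psi,\mD\vee\hat B)\le\delta$, then $\theta_j$ has a unital left inverse $\phi$ with $\|(\psi-\omega\phi)|_{\mD}\|\le h(\delta)$.
\item[(ii)] If $\psi$ is a normal state of $\mB(\mH)$ with $\delta(\psi,\mD\vee\mF_j^-)\le\delta$, then $\|(\psi-\psi E_j)|_{\mD}\|\le2h(\delta)$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Let $V$ be a frame at a disc in $D_-\cap\Sigma$. By \eqref{chain}, $B^j=VM^jV^*$. Undoing the identification made in \S\ref{sites}, the algebras called $\rho(M)'$ and $Q$ there become $V\hat M'V^*$ and
\[
\hat Q=V\hat M'V^*\cap\hat B\ \supset\ \mT .
\]
The algebra $V^*\hat QV$ commutes with $\hat M$. It lies in $\mA(o_{D_-})$ by Lemma \ref{comm}(i), so it also commutes with $M(\mZ_1^+)$. Hence
\[
\hat Q\subset B^j\subset V\hat M'V^* .
\]

By Lemma \ref{almost}(i) and Proposition \ref{exist}, $\psi|_{\hat B}$ is within $O(\delta^{1/8})$ of the state defined by a unital left inverse on the sites. Proposition \ref{other} then gives $\psi(1-\bar e)=O(\delta^{1/8})$. By Lemma \ref{canon}, the projection $\bar e$ is $\Gamma$-invariant, and there is an equivariant faithful normal expectation $\bar E$ of $\bar eV\hat M'V^*\bar e$ onto $\hat Q\bar e$.

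Put $\mD_1=\mD\vee\hat Q$. Restricting $\bar E$, we obtain an equivariant isometry
\[
L^2(\bar e\mD_1\bar e)=\bar e\mD_1\bar e\otimes_{\bar E}L^2(\hat Q\bar e)
\ \longrightarrow\
\bar eB^j\bar e\otimes_{\bar E}L^2(\hat Q\bar e)=L^2(\bar eB^j\bar e),
\]
which intertwines the left actions of $\bar e\mD_1\bar e$ and the right actions of $\hat Q$. Composing it with $\bar eJ\bar eJ$ gives an equivariant contraction $T:L^2(\mD_1)\to L^2(B^j)$ intertwining both actions of $\mT$.

Let $\xi=T(\psi|_{\mD_1})^{1/2}$. Then $\Delta(\xi)\le2\delta^{1/2}$ and
\[
\|(\omega_\xi-\psi)|_{\mD_1}\|\le4\,\psi(1-\bar e)^{1/2}.
\]
We normalize $\xi$ and apply Proposition \ref{exist} to $M^j$. All the constants depend only on $\kappa$.

(ii) Apply (i) to the algebra generated by $\mD$ and the relative commutant of $\theta_j$, and use $\omega\phi=\omega\phi E_j$.
\end{proof}

The same statements hold with the two hemispheres exchanged.

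\subsection{Statistics and conjugation}\label{stat}

\begin{lem}\label{end}
Let $D$ be a disc. Let $\Phi$ be a unital completely positive map into $\mB(\mH)$, defined on the $\mathrm C^*$-algebra generated by $B(o_D)$ and $\pi(\mA_0(\mM))$. Suppose that $\Phi\pi=\mathrm{id}$, that $\Phi(B(o_D))\subset\mR$, and that $\omega\Phi$ is normal on $B(o_D)$. Then $\pi$ has finite statistics.
\end{lem}
\begin{proof}
The range of $\pi$ lies in the multiplicative domain of $\Phi$. So $\Phi(B(o_D))\subset\mA(o_D)$ by \eqref{dual}, and $\Phi$ is normal on $B(o_D)$ because $\omega$ is faithful on $\mA(o_D)$.

Take frames $V_0,V_1$ at discs $D_0,D_1$ with disjoint closures in $D$. Then $\phi=\Phi\circ\ad V_0$ is a unital left inverse of $\rho$ on $\mA(o_D)$, and $\lambda=\phi(\eps)$ satisfies
\[
V_0\lambda V_0^*=V_1\,\Phi(V_0V_1^*)\,V_0^* .
\]
By bimodularity, the right-hand side does not change when $V_i$ is replaced by $V_iw$ with $w\in\mA(o_{D_i})$ unitary. By \textbf{G2} we can thus take both frames at regions spacelike to a given double cone $\mO$. The right-hand side then commutes with $\pi(\mA(\mO))$. So it lies in $\mR\cap\mR'$, and $\lambda$ is a real number. Proposition \ref{nonzero}, applied to $\omega\phi$, shows that $\lambda\ne0$.

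We conclude as in \cite{DHR71}. The symmetrizers $P_n^+$ and antisymmetrizers $P_n^-$ satisfy
\[
(n+1)P_{n+1}^\pm=\rho(P_n^\pm)\pm n\rho(P_n^\pm)\,\eps\,\rho(P_n^\pm).
\]
Applying $\phi$ gives $(1\pm n\lambda)P_n^\pm\ge0$. For $n>1/|\lambda|$, one of $P_n^\pm$ must vanish.
\end{proof}

\begin{thm}\label{main}
Under the assumptions of \S\ref{charges}, every covariant charge has finite statistics, both in Minkowski space and on the forward light cone. In particular, in Minkowski space every irreducible Poincar\'e covariant DHR or BF sector of positive energy is para-Bose or para-Fermi of finite order.
\end{thm}
\begin{proof}
In each case we construct a map $\Phi$ as in Lemma \ref{end}.

\smallskip
\emph{Minkowski case.} Let $V$ be a frame at $D^-$, and let $\psi$ be the vector state of $V\Omega$. For integers $y\ge0$ put
\[
V_y=U_\pi(-ye_3)VU(ye_3),\qquad\psi_y=\psi\circ\beta_{ye_3}=\omega\circ\ad V_y^* .
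\]
The region $o_{D^-}-ye_3$ is eventually spacelike to any double cone. So a pointwise weak limit point $\Phi$ of the maps $\ad V_y^*$, as $y\to\infty$, satisfies $\Phi\pi=\mathrm{id}$. It suffices to show that $\psi_y$ converges in norm on $B(o_{D^+})$.

Let $\delta_k=\delta(\psi,\mF_k^+\vee\mF_k^-)$, which tends to $0$ by Lemma \ref{almost}. Take $k$ large and $\mD=B(\mZ_k^+)$. For $j\ge k+y$, the automorphism $\beta_{ye_3}$ maps $\mD\vee\mF_j^-$ into $\mF_k^+\vee\mF_k^-$. So Proposition \ref{fill}(ii) applies to both $\psi$ and $\psi_y$ with $\delta=\delta_k$, and
\[
\|(\psi-\psi_y)|_{\mD}\|\le4h(\delta_k)+\|(\psi-\psi_y)|_{\mF_j^-}\| .
\]
As $j\to\infty$ the last term tends to $\|(\psi-\psi_y)|_{\mT}\|$, which is $0$ by Lemma \ref{tail}.

Since $\beta_{ye_3}(B(o_{D^+}))\subset\mD$ for $y\ge k$, we obtain
\[
\|(\psi_y-\psi_{y'})|_{B(o_{D^+})}\|\le\|(\psi-\psi_{y'-y})|_{\mD}\|\le4h(\delta_k),\qquad y'\ge y\ge k .
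\]
This is the required convergence.

\smallskip
\emph{Light cone case.} Here $\mT=\bC$. By Lemma \ref{almost} and Proposition \ref{fill}(ii) we can fix $k$ so that, for $\mD=B(\mZ_k^+)$,
\[
\|(\omega-\omega E_j)|_{\mD}\|\le\tfrac12,\qquad j\ge k .
\]
Let $\chi$ be a weak* limit point of $\omega E_j|_{\mD}$. It is $\Gamma$-invariant, because $E_j$ is equivariant and $\|(\omega\beta_s-\omega)|_{\mF_j^-}\|\to0$. Its normal part is invariant as well, and is non-zero by the last estimate. So $\mD$ has a $\Gamma$-invariant normal state $\chi_0$.

Choose a disc $D\subset D_k^+\setminus\ol{D_{k+1}^+}$ and put $\mD_0=B(\Gamma o_D)$. For $j>k$ we use Proposition \ref{fill}(i) with the hemispheres exchanged, so that the sites lie in $o_j^+$. Then $\mD_0\subset B^j$ by \eqref{chain}, and $\mD_0\vee\hat B\subset\mD$. The proposition applies to $\chi_0$ with $\delta=0$. It gives unital left inverses $\phi_j$ with $\omega\phi_j=\chi_0$ on $\mD_0$.

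For each local $A$ we have $\phi_j(\pi(A))=A$ once $j$ is large. Since $\phi_j$ is $\mR'$-bimodular, it maps $B(o_D)$ into $\mR$. A pointwise weak limit point $\Phi$ of the $\phi_j$ therefore satisfies the hypotheses of Lemma \ref{end}.
\end{proof}

In the settings of \cite{DHR74,BF82,DR90}, supplemented by \eqref{dual}, it follows that every irreducible Poincar\'e covariant sector of positive energy has a conjugate. It occurs in the canonical field system, and corresponds to a finite-dimensional representation of the compact gauge group.

\section{Conclusions and outlooks}\label{concl}

For the three kinds of localization used in four-dimensional flat spacetime, finite statistics follows from covariance, positivity of the energy and duality. The dimension enters through the existence of a non-amenable group of Lorentz transformations with causally disjoint invariant regions. There is no such group in two dimensions, in agreement with the low-dimensional examples of infinite statistics.

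\medskip

The result has two limits. First, duality is assumed for the regions $o_D$. On the light cone this follows from hypercone duality. In Minkowski space we have checked it for the free scalar field, but we do not know whether it follows from duality for double cones or spacelike cones.

Secondly, on the light cone Definition \ref{charge} asks for more than irreducibility of a Lorentz covariant cocycle. We have not shown that the electric charges of an interacting theory satisfy it. The comparison between the structures of \cite{CRV} and \cite{BR14} also remains open.

\medskip

Finally, the theorem of Buchholz and Fredenhagen derives localizability as well as finite statistics from an isolated mass shell. Here localizability is assumed, although only in the large regions $o_D$. It would be interesting to know whether this too follows from Lorentz covariance.

\end{document}
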